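\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumptions}[thm]{Assumptions}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathscr{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\su}{\mathsf{u}}
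\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}

\begin{document}

\title{Free transport up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Schwinger--Dyson equation for a polynomial potential $V_\mu-\lambda W$ on a finite weighted graph has a formal solution which counts planar maps. Let $\lambda_c$ be the radius of convergence of this count when the coefficients of $W$ are replaced by their absolute values. Under a mild non-degeneracy assumption on $W$, we show that free transport exists and is invertible for all $|\lambda|<\lambda_c$, so that the solution generates the free graph C*-algebra. At $|\lambda|=\lambda_c$, the solution is still the law of bounded operators, and these generate a von Neumann algebra isomorphic to the free graph algebra. No smallness or convexity is assumed, and for $W$ with nonnegative coefficients this is the entire range in which the count is finite. In particular, the critical Ising, Potts and $O(n)$ matrix models generate free group factors.
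\end{abstract}

\section*{Introduction}

A finite, connected, weighted graph $(\Gamma,\mu)$ determines an operator-valued semicircular family $(x_\e)$ indexed by its directed edges. This family generates a C*-algebra $\cS(\Gamma,\mu)$ and a von Neumann algebra $\cM(\Gamma,\mu)$. Up to a finite-dimensional summand, the latter is one of the interpolated free group factors of Dykema \cite{Dyk94} and R\u{a}dulescu \cite{Rad}. The graph with one vertex and $n$ loops gives a free semicircular $n$-tuple and $L(\F_n)$. The law of $(x_\e)$ solves the Schwinger--Dyson equation with potential
\[
V_\mu=\frac12\sum_{\e}\mu(\e)x_\e^*x_\e .
\]

For a perturbed potential $V_\mu-\lambda W$, the equation has a unique solution $\varphi_\lambda$ in formal power series. Its coefficients count planar maps whose vertices are the monomials of $W$ \cite{BIPZ,GMS06,GJSZ}. Guionnet and Shlyakhtenko \cite{GS} discovered that for one vertex and small $\lambda$, the law $\varphi_\lambda$ is the image of the semicircle law under an invertible analytic change of variables. It therefore generates the same operator algebras. Hartglass and Nelson \cite{HN} proved this for all finite weighted graphs. Beyond small coupling, transport has been constructed under convexity hypotheses by Dabrowski, Guionnet and Shlyakhtenko \cite{DGS} and by Jekel \cite{Jek}.

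The models of statistical mechanics on random planar maps are those in which $W$ has nonnegative coefficients. They are of greatest interest at the critical coupling $\lambda_c$, where the series $\varphi_\lambda$ becomes singular and large maps appear. Neither smallness nor convexity reaches this point. Already for $\frac12x^2-\lambda x^4$, where $\lambda_c=\frac1{48}$, the second derivative of the potential equals $-1$ at the ends of the critical support. For several variables there is in general no formula for $\lambda_c$, and the definition of $\varphi_\lambda$ does not make it evident that $\varphi_\lambda(f^*f)\geq0$ near $\lambda_c$.

In this paper, we identify the operator algebras of these models throughout their range of definition. We allow $W$ to have complex coefficients, in which case $\lambda_c$ is computed from their absolute values. The following is Theorem \ref{thm:main}.

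\begin{thm*}
Let $\Gamma$ have at least two edges. Let $W$ be a self-adjoint polynomial in which each variable that occurs does so in some term of degree at least three. For $-\lambda_c\leq\lambda\leq\lambda_c$, the series $\varphi_\lambda$ converges to the tracial law of a family of bounded operators, which generates a von Neumann algebra isomorphic to $\cM(\Gamma,\mu)$. For $|\lambda|<\lambda_c$, it generates a C*-algebra isomorphic to $\cS(\Gamma,\mu)$.
\end{thm*}

The proof replaces contraction estimates by positivity. We construct the transport as a formal series with nonnegative coefficients. The operator norms of its partial sums are then controlled by the moments of $\varphi_\lambda$, and a reflection argument bounds those moments uniformly up to $\lambda_c$. The same domination lets us run the transport backwards from any subcritical coupling.

At the critical point this inversion is unavailable, and we use trace-preserving flows instead. A Hamiltonian flow, again with nonnegative coefficients, shows that the algebra becomes a free group factor after taking a free product with $L(\F_\infty)$. We then remove the extra factor by adapting the long-word argument from OpenAI's proof that the free group factors are isomorphic \cite{OAI}, using an approximation criterion of Shlyakhtenko \cite{Shl26}. The subcritical theorem does not depend on these two works.

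\section{Free graph algebra}

Let $(\Gamma,V,E,\mu)$ be a finite, connected, undirected graph with at least two edges and positive vertex weights summing to one. Each edge with distinct endpoints gives two opposite directed edges $\e,\e^{\op}\in\vec E$. Each self-loop gives one directed edge $\e=\e^{\op}$. We write $s(\e),t(\e)$ for the source and target, and put $\mu(\e)=\sqrt{\mu(s(\e))\mu(t(\e))}$.

Let $B$ be the path $*$-algebra. It has a basis $(z_\gamma)$ indexed by paths, multiplication is concatenation, and $z_\e^*=z_{\e^{\op}}$. The paths of length zero are projections $p_v$, which span $D=\ell^\infty(V)$.

Let $(Q,\tau)$ be a tracial von Neumann algebra containing $D$, with $\tau(p_v)=\mu(v)$. A \emph{$\Gamma$-tuple} in $Q$ is a family $Y_\e\in p_{s(\e)}Qp_{t(\e)}$ with $Y_\e^*=Y_{\e^{\op}}$. Its \emph{law} is the functional $f\mapsto\tau(f(Y))$ on $B$. Algebras generated by tuples are understood to contain $D$, and all isomorphisms preserve the given traces.

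The free graph tuple is defined through creation operators on the Fock space of $\Gamma$ by
\[
x_\e=\sqrt[4]{\tfrac{\mu(s(\e))}{\mu(t(\e))}}\,\ell(\e)+\sqrt[4]{\tfrac{\mu(t(\e))}{\mu(s(\e))}}\,\ell(\e^{\op})^*.
\]
It generates $\cS(\Gamma,\mu)\subset\cM(\Gamma,\mu)$, with faithful trace $\tau$; see \cite[Section 1]{HN}. All moments $\tau(x_\gamma)$ are nonnegative. Disjoint sets of edges generate algebras which are free with amalgamation over $D$ \cite{Shl99}.

We write $\cL=L(\F_\infty)$, and we will use the following results.

\begin{fact}\label{fact:free}
\begin{enumerate}[(i)]
\item \cite{Har} Put $m_v=\sum_{s(\e)=v}\mu(t(\e))$. Then $\cM(\Gamma,\mu)$ is the direct sum of an interpolated free group factor and $\bigoplus_v\C r_v$, where $r_v\leq p_v$ has trace $\max(0,\mu(v)-m_v)$.
\item \cite{OAI} All interpolated free group factors are isomorphic to $\cL$. This includes all nonzero corners of $\cL$, and $D'*\cL$ for $D'$ finite-dimensional and abelian.
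\item \cite[Theorem 1.2]{Dyk93} If $q=1\oplus0$, then $q((N_1\oplus N_2)*\cL)q\cong N_1*q((\C\oplus N_2)*\cL)q$.
\item \cite{DR} If $q$ is a nonzero projection in a $\mathrm{II}_1$ factor $N$, then $q(N*\cL)q\cong qNq*\cL$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Proposition 1.1]{Shl26}}]\label{fact:aap}
Let $N_0\subset N\subset Q$ be tracial von Neumann algebras with separable predual. Suppose that for every finite $F\subset N$, every $y\in Q$ and every $\eta>0$, there is an automorphism $\alpha$ of $Q$ fixing $N_0$ pointwise with
\[
\max_{f\in F}\|\alpha(f)-f\|_2<\eta\qquad\text{and}\qquad \operatorname{dist}_2(y,\alpha(N))<\eta .
\]
Then there is an isomorphism of $N$ onto $Q$ fixing $N_0$ pointwise.
\end{fact}

\section{Free differential calculus}

\subsection{Derivations and notation}

The free difference quotients and cyclic derivatives are
\[
\p_\e z_\gamma=\sum_{\gamma=\alpha\e\beta}z_\alpha\otimes z_\beta,\qquad
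\D_\e z_\gamma=\sum_{\gamma=\alpha\e^{\op}\beta}z_\beta z_\alpha .
\]
We use the following notation.
\begin{itemize}
\item Tensors are multiplied in $B\otimes B^{\op}$, and $(f\otimes g)\#y=fyg$.
\item A \emph{vector field} is a family $u_\e\in p_{s(\e)}Bp_{t(\e)}$. It is \emph{self-adjoint} if $u_\e^*=u_{\e^{\op}}$. We put
\[
\delta_uf=\sum_\e\p_\e f\#u_\e,\qquad J(u)=\sum_\e\p_\e u_\e,\qquad (\nabla f)_\e=\mu(\e)^{-1}\D_\e f .
\]
\item $B_+$ is the cone of nonnegative combinations of paths, and $f\preceq g$ means $g-f\in B_+$. We obtain $|f|$ from $f$ by taking the absolute value of each coefficient, and say that $g$ \emph{dominates} $f$ if $|f|\preceq g$. For formal power series, these notions apply coefficientwise.
\item $B_R$ is the completion of $B$ in the norm $\|\sum c_\gamma z_\gamma\|_R=\sum|c_\gamma|R^{|\gamma|}$, and $\cO=\bigcap_RB_R$ is the algebra of entire series.
\end{itemize}

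\subsection{The Schwinger--Dyson equation}

\begin{assumptions}\label{ass}
Throughout, $W=W^*\in B$ is a nonzero linear combination of closed paths of positive length. Every edge which occurs in one of these paths occurs in one of them of length at least three.
\end{assumptions}

The last condition excludes examples such as $W=V_\mu$, in which a variance diverges at the critical coupling.

Put $U=V_\mu-\lambda W$ and $\xi_\e=(\D_\e U)^*=\mu(\e)z_\e^*-\lambda\D_{\e^{\op}}W$. The Schwinger--Dyson equation with potential $U$ is
\begin{equation}\label{SD}
\varphi(\xi_\e f)=(\varphi\otimes\varphi)(\p_\e f),\qquad f\in B,\ \e\in\vec E .
\end{equation}
We always require that $\varphi(p_v)=\mu(v)$ and that $\varphi$ vanish on paths which are not closed. A superscript $+$ will indicate an object constructed from $|W|$ in place of $W$.

\begin{lem}\label{lem:formal}
Equation \eqref{SD} has a unique formal solution $\varphi_\lambda=\sum_k\lambda^k\varphi_{(k)}$. Each $\varphi_{(k)}$ is a hermitian trace, $\varphi_{(0)}$ is the law of $x$, and $|\varphi_{(k)}(z_\gamma)|\leq\varphi^+_{(k)}(z_\gamma)$.
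\end{lem}

\begin{proof}
A closed path of positive length has a unique expression $z_\e^*f$, with $f$ a path from $s(\e)$ to $t(\e)$. Equation \eqref{SD} expresses the value of $\varphi_{(k)}$ on it through values of $\varphi_{(0)},\dots,\varphi_{(k)}$ on shorter paths and values of $\varphi_{(k-1)}$. For all other paths $f$, both sides of \eqref{SD} vanish. Induction on $k$ and on the length gives existence, uniqueness and the inequality.

By \cite[Section 3]{HN}, for small real $\lambda$ the equation is solved by the law $\psi_\lambda$ of a $\Gamma$-tuple, with norms bounded independently of $\lambda$. At $\lambda=0$ this tuple is $x$. The same induction gives $\psi_\lambda(f)=\sum_{k\leq n}\lambda^k\varphi_{(k)}(f)+O(\lambda^{n+1})$ for every $n$. Hence each $\varphi_{(k)}$ is a hermitian trace.
\end{proof}

The recursion above is Tutte's: $\varphi_{(k)}(z_\gamma)$ is a weighted count of planar maps with a root vertex of type $\gamma$ and $k$ vertices taken from $W$. This count grows at most exponentially in $k$ \cite{GMS06,GJSZ}.

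\begin{defn}
The \textbf{critical coupling} $\lambda_c>0$ is the radius of convergence of $\sum_\e\varphi^+_\lambda(z_\e^*z_\e)$.
\end{defn}

We will see in Proposition \ref{prop:bound} that $\lambda_c<\infty$.

\subsection{Dominated series}

\begin{lem}\label{lem:dom}
If $|f|\preceq g$, then $\|f(x)\|_2\leq\|g(x)\|_2$ and $\|f(x)\|\leq\|g(x)\|$.
\end{lem}

\begin{proof}
The moments of $x$ are nonnegative, so $\tau((f^*f)^n(x))\leq\tau((g^*g)^n(x))$. Take $n=1$, or take $2n$-th roots and let $n\to\infty$.
\end{proof}

For $G=\sum_k\lambda^kG_k\in B[[\lambda]]$ and a scalar $\lambda$, write $G^{[n]}(\lambda)=\sum_{k\leq n}\lambda^kG_k(x)$. We call $G$ \emph{tame} if it is dominated by a series $G^+$ with $\sup_n\|G^{+[n]}(\lambda_c)\|<\infty$.

\begin{lem}\label{lem:tame}
Let $G$ be tame, with the above supremum at most $C$. For $|\lambda|\leq\lambda_c$, the sums $G^{[n]}(\lambda)$ converge in $\|\cdot\|_2$ to an element $G(\lambda)\in\cM(\Gamma,\mu)$ of norm at most $C$. For $|\lambda|<\lambda_c$ the series converges absolutely in norm. The tame series form a $*$-algebra, and $G\mapsto G(\lambda)$ is a $*$-homomorphism for each $\lambda\in[-\lambda_c,\lambda_c]$.
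\end{lem}

\begin{proof}
Lemma \ref{lem:dom} gives $\|G^{[n]}(\lambda)\|\leq C$ and $\|G_k(x)\|\leq C\lambda_c^{-k}$. Elements of $B_+$ have nonnegative inner products when evaluated at $x$. Thus for $n'>n$,
\[
\|G^{[n']}(\lambda)-G^{[n]}(\lambda)\|_2^2\leq\|G^{+[n']}(\lambda_c)\|_2^2-\|G^{+[n]}(\lambda_c)\|_2^2,
\]
and the partial sums are Cauchy. A partial sum of $G^+H^+$ is dominated by a product of partial sums, so products of tame series are tame. Evaluation is multiplicative for $|\lambda|<\lambda_c$ by absolute convergence. It is multiplicative at $\pm\lambda_c$ by Abel's theorem in $L^2$, since multiplication is $\|\cdot\|_2$-continuous on bounded sets.
\end{proof}

\section{Free transport}

\subsection{The formal transport}

In this subsection all series are formal. We write $\varphi=\varphi_\lambda$ and $\varphi'=\frac{d}{d\lambda}\varphi_\lambda$, and extend both $\C[[\lambda]]$-linearly. As in \cite{DGS}, we obtain the transport by integrating a solution of the linearized Schwinger--Dyson equation; the linearized operator goes back to \cite{GMS07}. What matters here is that no subtraction occurs in the construction.

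\begin{lem}\label{lem:field}
There is a self-adjoint vector field $u(\lambda)$ over $B[[\lambda]]$, dominated by $u^+(\lambda)$, such that $\varphi'=\varphi\circ\delta_{u(\lambda)}$.
\end{lem}

\begin{proof}
By traciality, \eqref{SD} says that $\varphi(\delta_uU)=(\varphi\otimes\varphi)(J(u))$ for every vector field $u$. Put
\[
\Div u=\delta_uU-(1\otimes\varphi+\varphi\otimes1)J(u).
\]
Differentiating the equation in $\lambda$ gives
\begin{equation}\label{eq:lin}
\varphi'(\Div u)=\varphi(\delta_uW).
\end{equation}
This holds first for $u$ independent of $\lambda$, and then for all $u$ by linearity.

For two vector fields $u,\tilde u$, the Leibniz rule gives
\[
\sum_\e\p_\e(\delta_u\tilde u_\e)=(\delta_u\otimes1+1\otimes\delta_u)J(\tilde u)+\sum_{\e,\e'}(\p_{\e'}\tilde u_\e)(\p_\e u_{\e'}).
\]
The value of $\varphi\otimes\varphi$ on the last sum is symmetric in $u$ and $\tilde u$. Let $w_\e=\delta_u\tilde u_\e-\delta_{\tilde u}u_\e$, so that $\delta_w=[\delta_u,\delta_{\tilde u}]$. Then
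\begin{equation}\label{eq:sym}
\varphi(\delta_u\Div\tilde u)-\varphi(\delta_{\tilde u}\Div u)=\varphi(\delta_wU)-(\varphi\otimes\varphi)(J(w))=0.
\end{equation}

Write $\equiv$ for coefficientwise equality modulo $D$ and commutators. The functionals $\varphi'$ and $\varphi\circ\delta_u$ respect this relation. Let $\mathsf N$ multiply each path by its length. Let $\Sigma$ vanish on $D$ and divide every other path by its length. We have $\Div\nabla f\equiv\mathsf Nf-Kf$, where
\[
Kf=\lambda\,\delta_{\nabla f}W+(1\otimes\varphi+\varphi\otimes1)J(\nabla f).
\]
The first term of $K$ raises the order in $\lambda$, and the second lowers length. Therefore
\[
g(f)=\sum_{m\geq0}(\Sigma K)^m\Sigma f
\]
is a finite sum at each order in $\lambda$. It satisfies $g(f)=\Sigma Kg(f)+\Sigma f$, so $\Div\nabla g(f)\equiv f$.

Set $u=u(\lambda)=\nabla g(W)$. This field is self-adjoint because $K$ and $\Sigma$ commute with the involution. It is dominated by $u^+(\lambda)$ by Lemma \ref{lem:formal}. Given $f$, take $\tilde u=\nabla g(f)$. Then \eqref{eq:lin} and \eqref{eq:sym} give
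\[
\varphi'(f)=\varphi(\delta_{\tilde u}W)=\varphi(\delta_{\tilde u}\Div u)=\varphi(\delta_u\Div\tilde u)=\varphi(\delta_uf).\qedhere
\]
\end{proof}

For formal real variables $a,h$, define $T_{a,h}=\sum_{i,j}a^ih^jT_{ij}$, with $T_{ij}\colon B\to B$, by
\[
T_{a,0}=\mathrm{id},\qquad\tfrac{\p}{\p h}T_{a,h}=T_{a,h}\circ\delta_{u(a+h)} .
\]
This equation is solved recursively in powers of $h$. As the formal flow of $*$-derivations vanishing on $D$, the map $T_{a,h}$ is a $*$-homomorphism fixing $D$. The recursion also shows that $|T_{ij}f|\preceq T^+_{ij}|f|$. Moreover,
\begin{equation}\label{eq:cocycle}
\varphi_a\circ T_{a,h}=\varphi_{a+h},\qquad T_{0,a}\circ T_{a,h}=T_{0,a+h},
\end{equation}
because in each identity the two sides solve the same differential equation in $h$ and agree at $h=0$.

Put $F_\e=T_{0,\lambda}z_\e\in B[[\lambda]]$. The first identity in \eqref{eq:cocycle} says that $F$, with its coefficients evaluated at $x$, has \emph{formal law} $\varphi_\lambda$. That is, $\tau(f(F))=\varphi_\lambda(f)$ as formal series for all $f\in B$.

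\subsection{Estimates on the moments}

The next lemma is the source of uniformity up to $\lambda_c$. In the dual picture, where the terms of $W$ are polygons, its proof repeatedly reflects a polygon in the two sides meeting at one corner.

\begin{lem}\label{lem:fan}
Suppose that $\e$ occurs in $W$. There is $\kappa>0$ such that for all $0<\lambda<\lambda_c$,
\[
\limsup_{n\to\infty}\varphi^+_\lambda\big((z_\e z_\e^*)^n\big)^{1/2n}\leq(\kappa\lambda)^{-1}.
\]
\end{lem}

\begin{proof}
Write $\psi=\varphi^+_\lambda$, regarded as a function on $B_+$ with values in $[0,\infty]$. It is tracial. Put $m=\min_v\mu(v)$. Dropping terms from the recursion \eqref{SD} and using $\mu(\alpha)\leq1$, we obtain for every edge $\alpha$ and $f\in B_+$
\begin{equation}\label{eq:two}
\psi(z_\alpha f)\geq\lambda\,\psi\big((\D_\alpha|W|)f\big),\qquad\psi(z_\alpha^*z_\alpha f)\geq m\,\psi(p_{t(\alpha)}f).
\end{equation}

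Choose a path in $|W|$ of length at least three which contains $\e$, and let $w>0$ be its coefficient. A rotation of this path has the form $\alpha\gamma\beta$, where $\alpha,\beta$ are edges and $\gamma$ begins with $\e$. The reversed path also has coefficient $w$. Hence
\[
\D_{\alpha^{\op}}|W|\succeq wz_\gamma z_\beta,\qquad\D_\beta|W|\succeq wz_\gamma^*z_\alpha^* .
\]
Two applications of the first inequality in \eqref{eq:two} give
\[
\psi(z_\alpha^*f)\geq\lambda w\,\psi(z_\beta fz_\gamma)\geq(\lambda w)^2\,\psi(z_\alpha^*fz_\gamma z_\gamma^*).
\]
Iterate this $n$ times, starting from $f=z_\alpha$. Then use the second inequality in \eqref{eq:two} to delete $z_\alpha^*z_\alpha$, and to shorten each $z_\gamma z_\gamma^*$ from the middle until only $z_\e z_\e^*$ remains. The result is
\[
\psi(z_\alpha^*z_\alpha)\geq(\lambda w)^{2n}\,\psi\big(z_\alpha^*z_\alpha(z_\gamma z_\gamma^*)^n\big)\geq(\lambda w)^{2n}m^{1+n(|\gamma|-1)}\,\psi\big((z_\e z_\e^*)^n\big).
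\]
The left side is finite because $\lambda<\lambda_c$. Take $\kappa=wm^{(|\gamma|-1)/2}$.
\end{proof}

An \emph{enlargement} $\Gamma'$ of $\Gamma$ is obtained by adding finitely many edges. We write $B'$ and $\cO'$ for the corresponding algebras. Lemmas \ref{lem:dom} and \ref{lem:tame} apply equally to $\Gamma'$.

\begin{prop}\label{prop:bound}
We have $\lambda_c<\infty$, and there is a constant $C$ with the following property. Let $(G^+_\e)_{\e\in\vec E}$ be a self-adjoint tuple of series with coefficients in $B'_+$, for some enlargement $\Gamma'$, whose formal law is $\varphi^+_\lambda$. Then $\|G_\e^{+[n]}(\lambda_c)\|\leq C$ for all $n$, and
\begin{equation}\label{eq:tail}
\Big\|\sum_{k\geq m}\lambda_c^kG^+_{\e,k}(x)\Big\|_2^2\leq\sum_{k\geq2m}\lambda_c^k\varphi^+_{(k)}(z_\e^*z_\e)\xrightarrow[m\to\infty]{}0 .
\end{equation}
\end{prop}

\begin{proof}
Let $0<\lambda<\lambda_c$ and $Y=G_\e^{+[n]}(\lambda)$. The expansion of $\tau((YY^*)^j)$ consists of some of the nonnegative terms which make up $\varphi_\lambda^+((z_\e z_\e^*)^j)$. If $\e$ occurs in $W$, Lemma \ref{lem:fan} therefore gives $\|Y\|\leq(\kappa\lambda)^{-1}$. If it does not, then \eqref{SD} shows that the moments of $z_\e,z_\e^*$ are those of $x_\e,x_\e^*$, and so $\|Y\|\leq\|x_\e\|$.

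Taking $G^+=F^+$ and $n=0$ gives $\|x_\e\|\leq(\kappa\lambda)^{-1}$ for an edge occurring in $W$. Thus $\lambda_c<\infty$. Letting $\lambda\uparrow\lambda_c$ with $n$ fixed gives the constant $C$. By monotone convergence, $\varphi^+_{\lambda_c}(z_\e^*z_\e)\leq C^2$. Expanding the square on the left of \eqref{eq:tail} now proves that assertion.
\end{proof}

\subsection{Existence and invertibility}

\begin{thm}\label{thm:transport}
For $\lambda\in[-\lambda_c,\lambda_c]$, every series $\varphi_\lambda(f)$ converges absolutely. Its sum solves \eqref{SD} and is the law of the $\Gamma$-tuple $F(\lambda)$ in $\cM(\Gamma,\mu)$, whose entries have norm at most $C$. If $|\lambda|<\lambda_c$, then $C^*(F(\lambda))=\cS(\Gamma,\mu)$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:bound}, each $F_\e$ is tame. The first assertions follow from Lemma \ref{lem:tame}, which also gives $\varphi^+_{\lambda_c}(z_\gamma)\leq C^{|\gamma|}$. The same lemma shows that $\lambda\mapsto F_\e(\lambda)$ is holomorphic on the complex disc $|\lambda|<\lambda_c$, with values in $\cS(\Gamma,\mu)$.

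The second identity in \eqref{eq:cocycle} is the formal identity
\begin{equation}\label{eq:shift}
F_\e(a+h)=\sum_{i,j}a^ih^j\,(T_{ij}z_\e)(F(a)).
\end{equation}
Fix $a_0,h_0>0$ with $a_0+h_0=\lambda_c$. In the version of \eqref{eq:shift} for $|W|$, all coefficients are nonnegative. Hence the polynomial $a_0^ih_0^j(T^+_{ij}z_\e)(F^{+[n]}(a_0))$ is dominated by a partial sum of $F^+_\e(\lambda_c)$. Apply Lemma \ref{lem:dom} and let $n\to\infty$ to obtain
\[
\|(T_{ij}z_\e)(F(a))\|\leq Ca_0^{-i}h_0^{-j}\qquad(a\in\C,\ |a|\leq a_0).
\]
So the right side of \eqref{eq:shift} converges locally uniformly in norm on $\{|a|+|h|<\lambda_c\}\subset\C^2$. Both sides are holomorphic there and have the same Taylor series at the origin. They therefore agree.

It follows that $F_\e(a+h)\in C^*(F(a))$ for all real $a,h$ with $|a|+|h|<\lambda_c$, regardless of their signs. Starting at $\lambda$, we can reach $0$ in finitely many steps of length less than $\lambda_c-|\lambda|$. Hence $x_\e=F_\e(0)\in C^*(F(\lambda))$.
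\end{proof}

\section{Isomorphism results}

Fix $\lambda\in[-\lambda_c,\lambda_c]$, and put $X=F(\lambda)$ and $M=W^*(X)$. The cases which remain to be treated are $\lambda=\pm\lambda_c$.

If we enlarge $\Gamma$ and keep the same $W$, the construction leaves the old entries of $F$ unchanged and fixes the new variables. The solution for $\Gamma'$ is therefore $X'=(X,y)$, where $y$ consists of the free graph generators of the new edges. It is free from $X$ over $D$, and the law of $X'$ satisfies \eqref{SD} for $\Gamma'$. In this section, an element of $\cO'$ appearing inside a trace or a norm is evaluated at $X'$.

\subsection{Trace-preserving flows}

The next two lemmas are graph versions of constructions of Voiculescu \cite{Voi} and Shlyakhtenko \cite{Shl09}. Their proofs are in the appendix.

\begin{lem}\label{lem:flow}
Let $u$ be a self-adjoint vector field over $\cO'$ with $\tau(\delta_uf)=0$ for all $f\in B'$. There is a one-parameter group $(\alpha_\theta)$ of automorphisms of $W^*(X')$, fixing $D$, such that $\frac{d}{d\theta}\alpha_\theta(f(X'))=\alpha_\theta((\delta_uf)(X'))$ for all $f\in\cO'$.
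\end{lem}

\begin{lem}\label{lem:reaction}
Let $\eta$ be a new edge of $\Gamma'$. Let $\p\colon B'\to\cO'p_{s(\eta)}\otimes p_{t(\eta)}\cO'$ be a derivation which vanishes on $D$ and on the new variables, and maps the old variables into $\cO\otimes\cO$. Suppose that $\xi\in p_{t(\eta)}\cO p_{s(\eta)}$ satisfies $(\tau\otimes\tau)(\p f)=\tau(\xi f)$ for $f\in B'$. Then
\[
\mu(\eta)\,\tau(\p f\#z_\eta)=\tau(\p_{\eta^{\op}}f\#\xi),\qquad f\in B'.
\]
\end{lem}

\subsection{A stable isomorphism}

Let $y^1,y^2,\dots$ be copies of $x$, free from each other and from $M$ over $D$. Let $\cN$ be the von Neumann algebra they generate. The following proof is a free analogue of Hamiltonian Monte Carlo \cite{DKPR}, combined with monotone coupling from the past \cite{PW}.

\begin{prop}\label{prop:stable}
Let $E_0\subset E$, and let $M_0\subset M$ be generated by the entries of $X$ belonging to $E_0$. There is an isomorphism $M_0*_D\cN\cong M*_D\cN$ which is the identity on $M_0$.
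\end{prop}

\begin{proof}
Call the directed edges outside $E_0$ \emph{active}, and put $P=\nabla W$. Consider the vector field
\[
z_\e\mapsto y^j_\e,\qquad y^j_\e\mapsto-z_\e+\lambda P_\e(z)\qquad(\e\text{ active}),
\]
which is zero on the other variables. Apply Lemma \ref{lem:reaction} to $\p_\e$, $\xi_\e$ and the new edge parallel to $\e$, and sum over the active $\e$. This verifies the hypothesis of Lemma \ref{lem:flow}. Extend the resulting flow $\alpha^j_\theta$ to $Q=M*_D\cN$ by letting it fix the other tuples $y^i$. It fixes $M_0$ pointwise. Put $\beta_m=\alpha^1_{\pi/2}\circ\dots\circ\alpha^m_{\pi/2}$ and $\beta_0=\mathrm{id}$.

For $0\leq\theta\leq\pi/2$, the tuple $Z^m(\theta)=\beta_{m-1}\alpha^m_\theta(X)$ has law $\varphi_\lambda$. Its inactive entries are those of $X$. Its active entries satisfy
\begin{equation}\label{eq:duhamel}
Z_\e^m(\theta)=(\cos\theta)Z_\e^m(0)+(\sin\theta)y^m_\e+\lambda\int_0^\theta\sin(\theta-r)P_\e(Z^m(r))\,dr,
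\end{equation}
with $Z^1(0)=X$ and $Z^{m+1}(0)=Z^m(\pi/2)=\beta_m(X)$.

Solve these equations formally in $\lambda$, starting from the variables $z$ in place of $X$. This gives series $\Psi^m_\theta(z,y^1,\dots,y^m)$ with polynomial coefficients. The sines and cosines in \eqref{eq:duhamel} are nonnegative, so $\Psi^m_\theta$ is dominated by $\Psi^{m+}_\theta$. Substitute the formal series $F$ for $z$, and call the result $G^m_\theta$. It is dominated by $G^{m+}_\theta$.

Solutions of differential equations depend holomorphically on parameters. So for small couplings, $G^m_\theta$ converges to the corresponding $Z^m(\theta)$, and its formal law is therefore $\varphi_\lambda$. Applying this to $|W|$, Proposition \ref{prop:bound} shows that $G^m_\theta$ is tame, with constant $C$ independent of $m$ and $\theta$. By Lemma \ref{lem:tame} and dominated convergence, its sum at our fixed $\lambda$ is a bounded solution of \eqref{eq:duhamel}. Polynomials are $\|\cdot\|_2$-Lipschitz on bounded sets, so bounded solutions are unique by Gronwall's inequality. Hence $G^m_{\pi/2}(\lambda)=\beta_m(X)$.

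Since $\cos(\pi/2)=0$, the active entries after the $j$-th step are $y^j_\e+O(\lambda)$. Thus if two inputs have the same inactive entries and agree modulo $\lambda^k$, the outputs agree modulo $\lambda^{k+1}$. It follows that the part of $\Psi^m_{\pi/2}$ of order less than $m$ is a polynomial $\Pi_m$ which does not involve any active $z_\e$. In particular, the entries of $\Pi_m(X,y)$ lie in $N=M_0*_D\cN$, and by domination they have norm at most $C$. The series $G^m_{\pi/2}-\Pi_m(F,y)$ is dominated by the part of $G^{m+}_{\pi/2}$ of order at least $m$. So \eqref{eq:tail} gives
\[
\|\beta_m(X_\e)-\Pi_m(X,y)_\e\|_2\longrightarrow0.
\]

Finally, perform this construction with $y^{n+1},y^{n+2},\dots$ in place of $y^1,y^2,\dots$. The automorphisms $\beta_m$ then fix $M_0,y^1,\dots,y^n$, and they move any given polynomial in $X,y^1,\dots,y^n$ arbitrarily close to $N$. As $n$ is arbitrary, their inverses verify the hypothesis of Fact \ref{fact:aap}.
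\end{proof}

\begin{cor}\label{cor:stable}
$M*\cL\cong\cL$.
\end{cor}

\begin{proof}
For large $n$, Fact \ref{fact:free}(i),(ii) gives $W^*(y^1,\dots,y^n)\cong\cL\cong D*\cL$. After a unitary conjugation, this isomorphism is the identity on $D$. Grouping the $y^j$ into blocks of size $n$ shows that $\cN\cong D*\cL$ over $D$. Proposition \ref{prop:stable} with $E_0=\emptyset$ now gives $M*\cL\cong M*_D\cN\cong\cN\cong\cL$.
\end{proof}

Proposition \ref{prop:stable} also gives $M_0\subset M$ the usual mixing property of a free factor (\textit{cf.} \cite{Pop}).

\begin{cor}\label{cor:mix}
Let $f_1,\dots,f_m\in M\ominus M_0$. Let $u_0^{(n)},\dots,u_m^{(n)}$ be bounded sequences in $M_0$ tending weakly to zero. Then $u_0^{(n)}f_1u_1^{(n)}\cdots f_mu_m^{(n)}\to0$ weakly. The same holds if $u_0^{(n)}$ or $u_m^{(n)}$ or both are omitted, provided at least one sequence remains.
\end{cor}

\begin{proof}
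Regard $M$ as a subalgebra of $M_0*_D\cN$. By Kaplansky density, we may assume that each $f_i$ is a word $b_0n_1b_1\cdots n_lb_l$ with $l\geq1$, $n_j\in\cN\ominus D$, $b_j\in M_0$, and $b_j\perp D$ for $0<j<l$. In the product, each $u_i^{(n)}$ lies inside a weakly null letter from $M_0$. Since $D$ is finite-dimensional, the expectation of that letter onto $D$ tends to zero in norm. Up to a vanishing error, the product is thus a word of the same form, of fixed length, with a weakly null letter. Its inner product with any fixed word tends to zero.
\end{proof}

\subsection{Removing the free factor}

Let $p=p_v$ for a vertex $v$ of minimal weight. Choose an edge $\e_1$ with source $v$. Put $a=z_{\e_1}$ if $\e_1$ is a self-loop, and $a=z_{\e_1}z_{\e_1}^*$ otherwise. Let $A\subset pMp$ be the von Neumann algebra with unit $p$ generated by $a(X)$. Note that $A=pW^*(X_{\e_1})p$.

Choose a second edge $\e_2\notin\{\e_1,\e_1^{\op}\}$ as follows. If there is one with source $v$, take it and put $\pi=p$. Otherwise there is one with source $t(\e_1)$; take it and put $\pi=z_{\e_1}$. Define
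\[
c=\pi\pi^*\in\{p,a\},\qquad
b=\begin{cases}\pi z_{\e_2}\pi^*&\text{if $\e_2$ is a self-loop,}\\ \pi z_{\e_2}z_{\e_2}^*\pi^*&\text{otherwise.}\end{cases}
\]

\begin{lem}\label{lem:atoms}
\begin{enumerate}[(i)]
\item No $X_\e X_\e^*$ has a nonzero eigenvalue. If $\e$ is a self-loop, then $X_\e$ has no eigenvalue in its corner.
\item $a(X)$ has no eigenvalue in $pMp$. In particular, $c(X)$ has support $p$.
\item The conditional distribution of $b(X)$ given $A$ is almost surely atomless.
\end{enumerate}
\end{lem}

The proof is in the appendix. Now let $G_k=\Z^k*\Z$, with generators $\su_1,\dots,\su_k$ for $\Z^k$ and $\sv$ for $\Z$. A choice of real frequencies $\omega_0,\dots,\omega_k$ defines a unitary representation of $G_k$ in $p\cO p$, and hence in $pMp$, by
\[
\su_j\mapsto e^{i\omega_ja},\qquad\sv\mapsto e^{i\omega_0b}.
\]
We denote group elements and their images by the same letters.

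\begin{lem}\label{lem:freq}
For each $k$, there is a sequence of choices of frequencies along which every $g\in G_k\setminus\{1\}$ tends weakly to zero in $pMp$.
\end{lem}

\begin{proof}
It suffices to handle finitely many group elements and test vectors, up to a given error. By Lemma \ref{lem:atoms}(iii) and Wiener's theorem, $\|E_A(\sv^n)\|_2^2$ and $|\tau(f\sv^n)|^2$ have Ces\`aro mean zero in $\omega_0$, for all $n\neq0$ and $f\in M$. Fix $\omega_0$ so that the finitely many relevant quantities are small. This handles the powers of $\sv$. In every other reduced word, it lets us replace each syllable $\sv^n$ by $\sv^n-E_A(\sv^n)$, which has norm at most $2$, with a small error in $\|\cdot\|_2$.

By Lemma \ref{lem:atoms}(ii) and Wiener's theorem, there is a sequence of choices of $\omega_1,\dots,\omega_k$ along which every nontrivial element of $\Z^k$ tends weakly to zero. Apply Corollary \ref{cor:mix} with $M_0=W^*(X_{\e_1})$.
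\end{proof}

\begin{lem}\label{lem:MP}
Put $g_j=\su_1\sv\su_2\sv\cdots\sv\su_j$ and $Y_k=k^{-1/2}\sum_{j=1}^kg_j\in\R[G_k]$. As $k\to\infty$, the moments of $Y_k^*Y_k$ in the canonical trace converge to those of the free Poisson law of rate one.
\end{lem}

This count is also in the appendix. The use of a long word and the free Poisson law in the next proof comes from \cite{OAI}. Here the group law holds only in a limit, and there is a conjugate variable to be controlled.

\begin{prop}\label{prop:absorb}
$pMp\cong pMp*\cL$.
\end{prop}

\begin{proof}
Add a self-loop at $v$, with generator $S$. Write $\tr=\tau/\tau(p)$, and use $\tr$ for $L^q$-norms in the corner. Then $pW^*(X,S)p=pMp*W^*(S)$, with $S$ a standard semicircular element.

\smallskip
\emph{Step 1: a family of derivations.} Let $r_0$ be a real polynomial and put $\chi=c\,r_0(c)$. Let $\Lambda=i\pi^*r_0(c)S\chi\pi$. Define a tensor-valued derivation $\p$, vanishing on $D$ and on all variables other than $z_{\e_2},z_{\e_2}^*$, by requiring that $f\mapsto\p f\#S$ be the $*$-derivation with
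\[
z_{\e_2}\mapsto\Lambda z_{\e_2}+z_{\e_2}\Lambda^*\quad\text{if $\e_2$ is a self-loop},\qquad z_{\e_2}\mapsto\Lambda z_{\e_2}\quad\text{otherwise}.
\]
Then $\p a=0$ and $\p b\#S=i[\chi S\chi,b]$. Let $d\colon G_k\to\R[G_k]$ be the cocycle with $d(\su_j)=0$ and $d(\sv)=1-\sv$. The Leibniz rule gives
\begin{equation}\label{eq:dg}
\p g=i\sum_{g'\in G_k}d(g)_{g'}\;g'\chi\otimes\chi g'^{-1}g .
\end{equation}

For $f_1,f_2\in B$ we have $(\tau\otimes\tau)((\p_\e f)(f_1\otimes f_2))=(\tau\otimes\tau)(f_1(\p_\e f)f_2)$, with the outer bimodule action on the right. Applying \eqref{SD} to $f_1ff_2$ shows that this is the trace of $f$ against an element of $B$. Hence there is $\xi=\xi^*\in pBp$ with $(\tr\otimes\tr)(\p f)=\tr(\xi f)$ for $f\in p\cO'p$.

For $g\in G_k$, define $\p^g$ by $\p^gf\#S=\p f\#(gSg^*)$. Applying the last identity to $gfg^*$ gives $(\tr\otimes\tr)(\p^gf)=\tr(\xi^gf)$, where
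\[
\xi^g=g^*\xi g-\zeta_g-\zeta_g^*,\qquad\zeta_g=g^*(\tr\otimes1)(\p g).
\]
Extend these definitions linearly to $\p^h$ and $\xi^h$ for $h\in\R[G_k]$. By Lemma \ref{lem:reaction}, the vector field
\begin{equation}\label{eq:field}
z_\e\mapsto\p^hz_\e\#S,\qquad S\mapsto-\xi^h
\end{equation}
satisfies the hypothesis of Lemma \ref{lem:flow}.

\smallskip
\emph{Step 2: the size of the field.} Fix $\chi$, $k$ and $h$, and take limits along the sequence of Lemma \ref{lem:freq}. By \eqref{eq:dg},
\[
\zeta_g=i\sum_{g'}d(g)_{g'}\tr(g'\chi)\,g^*\chi g'^{-1}g .
\]
The term $g'=1$ is skew-adjoint, and all other terms tend to zero in norm. So $\|\xi^g-g^*\xi g\|\to0$. For $g\neq1$ it follows that
\[
\tr(g^*\xi g\xi)=(\tr\otimes\tr)(\p^g\xi)+o(1)\longrightarrow0,
\]
because $\p\xi$ is a fixed finite tensor and $g\to0$ weakly. Thus the elements $\xi^g$ are asymptotically orthogonal. So are the elements $gSg^*$, by freeness. We conclude that
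\begin{equation}\label{eq:small}
\limsup\Big(\|\xi^h\|_2+\max_\e\|\p^hz_\e\#S\|_2\Big)\leq C_\chi\|h\|_{\ell^2},
\end{equation}
where $C_\chi$ does not depend on $k$ or $h$.

\smallskip
\emph{Step 3: a long word.} Let $\sw=g_k\sv$, so that $d(\sw)=\sqrt k\,Y_k(1-\sv)$. For real polynomials $q$ and $r$, take
\[
h=k^{-1/2}\,r(\sv)\,q(Y_k^*Y_k)\,Y_k^* .
\]
Write $\hat g=g\otimes g^*$, extended linearly. This is a $*$-representation of $\R[G_k]$ in $pMp\otimes(pMp)^{\op}$, whose trace converges to the canonical trace along our sequence. By \eqref{eq:dg}, $\p^h\sw\#S=i(\Xi\#S)\sw$, where
\[
\Xi=\hat Y_k\,\big[(1-\hat\sv)(\chi\otimes\chi)r(\hat\sv)\big]\,q(\hat Y_k^*\hat Y_k)\,\hat Y_k^* .
\]
By freeness, $\|\Xi\#S-S\|_2=\|\Xi-1\|_2$.

We now make our choices in order.
\begin{enumerate}
\item The free Poisson law of rate one has no atom at zero. Choose $q$ so that $tq(t)$ is close to $1$ in $L^2$ of this law. By Lemma \ref{lem:MP}, $Y_kq(Y_k^*Y_k)Y_k^*$ is then $\|\cdot\|_2$-close to $1$ for all large $k$. Also, $\|Y_k\|_6$ and $\|q(Y_k^*Y_k)Y_k^*\|_6$ are bounded in $k$.
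\item Choose $r$ with $(1-\sv)r(\sv)=1-\frac1n\sum_{j<n}\sv^j$ and $n$ large, so that this element is close to $1$ in $L^6$.
\item By Lemma \ref{lem:atoms}(ii), we may choose $r_0$ with $\chi$ as close to $p$ in $L^6$ as we wish. This makes the bracket in $\Xi$ close to $1$ in $L^6$ in the limit, for every $k$.
\item Choose $k$ large. Since $\|h\|_{\ell^2}=O(k^{-1/2})$, this makes the right side of \eqref{eq:small} small.
\item Choose the frequencies far along the sequence.
\end{enumerate}
H\"older's inequality with three $L^6$-norms shows that $\|\Xi-1\|_2$ is small. Thus for any $\varepsilon>0$ we can arrange
\[
\|\xi^h\|_2<\varepsilon,\qquad\max_\e\|\p^hz_\e\#S\|_2<\varepsilon,\qquad\|\p^h\sw\#S-iS\sw\|_2<\varepsilon .
\]
For $\theta>0$, the flow $\alpha_\theta$ of \eqref{eq:field} then moves $S$ and each $X_\e$ by at most $\theta\varepsilon$ in $\|\cdot\|_2$. Differentiating $e^{-i\theta S}\alpha_\theta(\sw)$ gives
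\[
\|\alpha_\theta(\sw)-e^{i\theta S}\sw\|_2\leq(\theta+\theta^2)\varepsilon .
\]

\smallskip
\emph{Step 4: conclusion.} Fix a Haar unitary $H_0$ generating $W^*(S)$. As $\theta\to\infty$, the distribution of $e^{i\theta S}$ tends to Haar measure. Cutting the circle into short arcs and adjusting the spectral projections, we find for large $\theta$ a Haar unitary $H$ which generates $W^*(S)$ and is $\|\cdot\|_2$-close to $e^{i\theta S}$. Fix such a $\theta$, and then take $\varepsilon$ small.

The unitary $H_0\sw^*$ is Haar and free from $pMp$, and together they generate $pMp*W^*(S)$. So there is an automorphism $\beta$ of this algebra which fixes $pMp$ and sends $H$ to $H_0\sw^*$. The automorphism $\beta\alpha_\theta$ almost fixes any prescribed finite subset of $pMp$, and it sends $\sw\in pMp$ close to $H_0$. Hence any prescribed $*$-polynomial in $H_0$ and elements of $pMp$ is close to $\beta\alpha_\theta(pMp)$.

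Fact \ref{fact:aap} gives $pMp\cong pMp*L(\Z)$. Applying this twice and using $L(\F_2)\cong\cL$ completes the proof.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $W$ satisfy Assumptions \ref{ass}, and let $\lambda\in[-\lambda_c,\lambda_c]$. Then $\varphi_\lambda$ converges absolutely to the law of a bounded $\Gamma$-tuple $X$, which solves the Schwinger--Dyson equation with potential $V_\mu-\lambda W$. There is a trace-preserving isomorphism
\[
W^*(X)\cong\cM(\Gamma,\mu)
\]
fixing every $p_v$. If $|\lambda|<\lambda_c$, it can be chosen to carry $C^*(X)$ onto $\cS(\Gamma,\mu)$.
\end{thm}

\begin{proof}
In view of Theorem \ref{thm:transport}, it remains to identify $M$. Let $q$ be the central support of $p$ in $M$. By Proposition \ref{prop:absorb}, $pMp$ is a $\mathrm{II}_1$ factor, and hence so is $qM$. By Fact \ref{fact:free}(iv), the factors $qM$ and $qM*\cL$ have isomorphic corners of the same trace. Therefore $qM\cong qM*\cL$.

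We claim that $(1-q)X_\e=0$ for all $\e$. This holds for $\e_1$, and it passes from $\e$ to $\e^{\op}$. Suppose it holds for $\e$, and let $\e'\notin\{\e,\e^{\op}\}$ have source $t(\e)$. Let $e$ be the left support of $X_{\e'}$, and put $f=(1-q)e$ and $M_0=W^*(X_{\e'})$. By Lemma \ref{lem:atoms}(i), $eM_0e$ contains unitaries $u_n$ tending weakly to zero. They commute with $f_0=f-E_{M_0}(f)$, so $f_0=u_nf_0u_n^*\to0$ weakly by Corollary \ref{cor:mix}. Thus $f\in M_0$. Equation \eqref{SD} and Kaplansky density now give
\[
\mu(s(\e))\,\tau(f)=\tau(\xi_\e X_\e f)=0 .
\]
So $(1-q)X_{\e'}=0$. The claim follows because $\Gamma$ is connected.

Consequently $(1-q)M=\bigoplus_v\C r_v$, where $r_v=(1-q)p_v$. Corollary \ref{cor:stable} and Fact \ref{fact:free}(ii),(iii) give
\[
\cL\cong q(M*\cL)q\cong qM*\cL\cong qM .
\]

It remains to compute $\tau(r_v)$ for each vertex $v$. Let $e_v\leq p_v$ be the kernel projection of $b_v=\sum_{s(\e)=v}X_\e X_\e^*$. Then $r_v\leq e_v$. Also $Me_v=\C e_v$ and $qM$ is diffuse, so $e_v=r_v$. If there is a self-loop at $v$, then $r_v=0$ by Lemma \ref{lem:atoms}(i), and $m_v\geq\mu(v)$.

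Otherwise put $R=(\zeta p_v-b_v)^{-1}$. Apply \eqref{SD} to $RX_\e$ for large $|\zeta|$, sum over $s(\e)=v$, and continue analytically to $\zeta<0$. This gives
\[
\sum_{s(\e)=v}\tau(\xi_\e RX_\e)=\tau(R)\big(m_v-\mu(v)+\zeta\tau(R)\big).
\]
Multiply by $\zeta$ and let $\zeta\uparrow0$. Since $\|RX_\e\|\leq|\zeta|^{-1/2}$, we obtain $\tau(r_v)(m_v-\mu(v)+\tau(r_v))=0$. The support of $b_v$ has trace at most $m_v$, so $\tau(r_v)=\max(0,\mu(v)-m_v)$.

Comparison with Fact \ref{fact:free}(i),(ii) gives an isomorphism $M\cong\cM(\Gamma,\mu)$ which matches the projections $r_v$. A unitary conjugation in the factor summand makes it fix every $p_v$.
\end{proof}

\begin{cor}
Let $W\in\C\langle z_1,\dots,z_n\rangle$, $n\geq2$, have nonnegative coefficients and satisfy Assumptions \ref{ass}. Suppose that the planar map sums for $z_1^2,\dots,z_n^2$ with potential $\frac12\sum_iz_i^2-W$ are finite. Then the planar map sums for all monomials are the moments of a bounded self-adjoint tuple in a tracial von Neumann algebra, and this tuple generates $L(\F_n)$. If the sums remain finite for $(1+\varepsilon)W$ with some $\varepsilon>0$, then the tuple generates the semicircular C*-algebra, and every self-adjoint polynomial in it has connected spectrum.
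\end{cor}

\begin{proof}
The two hypotheses give $\lambda_c\geq1$ and $\lambda_c>1$, respectively. The last assertion holds because the semicircular C*-algebra has no nontrivial projections.
\end{proof}

\begin{rem}
The corollary applies to the Ising, Potts and $ABAB$ matrix models, and to the $O(n)$ model for positive integers $n$, on the whole of their critical surfaces. The loop models of \cite{GJSZ} on a finite graph have potentials built from Temperley--Lieb diagrams, and these have nonnegative coefficients in the path basis. For such models, Theorem \ref{thm:main} extends the isomorphisms of \cite{HN} from small weights to all subcritical and critical weights. It applies to the corners at each vertex as well, since the projections $p_v$ are fixed.
\end{rem}

\begin{rem}
If $W\in B_+$ and $\lambda>\lambda_c$, then \eqref{SD} has no solution with nonnegative moments. Indeed, by the induction in Lemma \ref{lem:formal}, such a solution would dominate every partial sum of $\varphi_\lambda$. In this sense the range in Theorem \ref{thm:main} is optimal. When signs are present, a solution may exist beyond $\lambda_c$, and we make no claim about it. At $|\lambda|=\lambda_c$, we have not determined the C*-algebra, nor whether the particular tuple $F(\lambda)$ generates all of $\cM(\Gamma,\mu)$.
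\end{rem}

\section*{Appendix}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:flow}}]
Fix $R>\max(1,\max_\e\|X'_\e\|)$. For $R\leq R_1<R_2\leq R+1$, the Cauchy estimate gives $\|\delta_uf\|_{R_1}\leq K(R_2-R_1)^{-1}\|f\|_{R_2}$, where $K=\max_\e\|u_\e\|_{R+1}$. Splitting $[R,R+1]$ into $n$ equal parts gives $\|\delta_u^nf\|_R\leq(Kn)^n\|f\|_{R+1}$. So for small real $\theta$, the series $e^{\theta\delta_u}$ defines a $*$-homomorphism $\cO'\to B'_R$.

By continuity, $\tau\circ\delta_u$ vanishes on $\cO'$. Hence $(e^{\theta\delta_u}z)(X')$ has the same law as $X'$, and it defines a trace-preserving endomorphism $\alpha_\theta$ of $W^*(X')$. Absolute convergence gives $\alpha_\theta\alpha_{\theta'}=\alpha_{\theta+\theta'}$ for small $\theta,\theta'$, together with the stated derivative. Thus these maps are automorphisms, and they extend to a one-parameter group.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:reaction}}]
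We may assume that $f$ is a closed path. On the left, use traciality to move the inserted $z_\eta$ to the front, and apply \eqref{SD} for the edge $\eta^{\op}$. On the right, move $\xi$ to the front and apply the hypothesis. Both sides become
\[
\sum\tau(b''f_1)\,\tau(f_2b').
\]
Here the sum runs over all ways of writing a rotation of $f$ as $z_\e f_1z_{\eta^{\op}}f_2$ with $\e\in\vec E$, and over the terms $b'\otimes b''$ of $\p z_\e$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:atoms}}]
This is a conditional form of the principle that conjugate variables exclude atoms (\textit{cf.} \cite{MSW}). We first prove (iii), assuming that $c$ has support $p$. Let $R=(\zeta p-b)^{-1}$, and let $f$ be a polynomial in $a$.

If $\e_2$ is a self-loop, apply \eqref{SD} for $\e_2$ to $\pi^*fR\pi$. Otherwise put $\rho=\pi X_{\e_2}$ and $p'=p_{t(\e_2)}$, and apply it to $\pi^*fR\rho$, using $\p_{\e_2}(R\rho)=R\pi\otimes(p'+\rho^*R\rho)$. In both cases we obtain
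\begin{equation}\label{eq:res}
E_A(R\kappa)=\Theta(\zeta)\,c\,E_A(R),
\end{equation}
first for large $|\zeta|$ and then for all nonreal $\zeta$. Here
\begin{align*}
\kappa&=\pi\xi_{\e_2}\pi^*,&\Theta(\zeta)&=\tau(cR)&&\text{if $\e_2$ is a self-loop},\\
\kappa&=\rho\xi_{\e_2}\pi^*,&\Theta(\zeta)&=\tau(p')-\tau(p)+\zeta\tau(R)&&\text{otherwise}.
\end{align*}

Write $A=L^\infty(\Omega)$. Left multiplication by $b$ commutes with right multiplication by $A$. Disintegrating their joint spectral measures, we see that $E_A(R)(\omega)$ and $E_A(R\kappa)(\omega)$ are the Cauchy transforms of the conditional distribution $\nu_\omega$ of $b$ and of a finite complex measure $\nu_\omega^\kappa$. For almost every $\omega$, equation \eqref{eq:res} holds for all nonreal $\zeta$. If $\theta$ is an atom of $\nu_\omega$, multiplying by $\zeta-\theta$ gives
\[
\lim_{\eta\downarrow0}\Theta(\theta\pm i\eta)=\frac{\nu_\omega^\kappa(\{\theta\})}{c(\omega)\,\nu_\omega(\{\theta\})}.
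\]
The two limits are conjugate and equal, hence real.

For a finite positive measure, the set of points at which the imaginary part of its Cauchy transform tends to zero is a null set for that measure. In the self-loop case, $\Theta$ is the Cauchy transform of a measure equivalent to the distribution of $b$. So for almost every $\omega$, all atoms of $\nu_\omega$ lie in one fixed null set for that distribution. This set is $\nu_\omega$-null for almost every $\omega$, so there are no atoms.

In the other case, the same argument applied to $\tau(R)$ excludes atoms $\theta\neq0$. At zero we have $\nu^\kappa_\omega(\{0\})=0$, since $1_{\{0\}}(b)\rho=0$. An atom there would therefore force $\tau(p')-\tau(p)+\tau(1_{\{0\}}(b))=0$. As $\tau(p')\geq\tau(p)$, this gives $1_{\{0\}}(b)=0$. So almost surely there is no atom at zero either.

Finally, run the same argument for an arbitrary edge $\e$ in place of $\e_2$, with $\pi=c=p=p_{s(\e)}$ and with $\C p$ in place of $A$. Minimality of the weight was used only for the atom at zero of an edge which is not a self-loop. This proves (i), and for $\e=\e_1$ it proves (ii). The assumption on $c$ made at the start is therefore justified.
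\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:MP}}]
The $m$-th moment is $k^{-m}$ times the number of solutions of
\[
g_{i_1}^{-1}g_{j_1}\cdots g_{i_m}^{-1}g_{j_m}=1 .
\]
The images of the $g_j$ in $\Z^k$ are linearly independent, so $(j_1,\dots,j_m)$ must be a permutation of $(i_1,\dots,i_m)$. After discarding $O(k^{m-1})$ tuples, we may assume that the indices $i_l$ are at least $3$ and differ pairwise by at least $3$.

Order them as $n_1<\dots<n_m$. The words $g_{n_1},g_{n_1}^{-1}g_{n_2},\dots,g_{n_{m-1}}^{-1}g_{n_m}$ involve disjoint sets of the $\su_j$, with at least three in each. In a reduced product of these words and their inverses, each junction cancels at most one pair $\sv^{-1}\sv$, and it leaves a nontrivial syllable from $\Z^k$. So these words freely generate a free group, and hence so do $g_{n_1},\dots,g_{n_m}$.

The displayed equation therefore holds exactly when equal indices form a non-crossing pairing of the $2m$ positions. The number of these pairings is the $m$-th Catalan number, which is the $m$-th moment of the free Poisson law of rate one.
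\end{proof}

\end{document}
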